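\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\p}{\partial}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\PP}{\mathcal{P}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ree}{Re}
\DeclareMathOperator{\Imm}{Im}
\numberwithin{equation}{section}

\begin{document}
\title[Frequencies in the parabolic Signorini problem]{Frequencies and uniqueness of blow-ups for the parabolic Signorini problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the vanishing orders that occur in the parabolic Signorini problem. In every dimension, the non-integer ones are exactly the critical values of a sequence of $C^1$ functions on finite dimensional spaces of odd polynomials. It follows that orders outside $\frac12\mathbb Z$ occur already in two space dimensions, where we also show that the set of all orders is countable. For $W^{1,1}_p$ coefficients with $p>n+2$, we prove in every dimension that the blow-up is unique, with a power rate, at the largest order in each interval $(2k+1,2k+2)$. In the plane it is unique at every order between $3$ and $4$.
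\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper is concerned with the free boundary points of the parabolic Signorini problem whose vanishing order is not an integer. Let $n\ge2$, $Q_1:=B_1\times(-1,0]$, $Q_1^+:=Q_1\cap\{x_n>0\}$ and $Q_1':=Q_1\cap\{x_n=0\}$. We consider solutions to
\begin{equation}\label{eq:main}
\begin{split}
\p_tu-\p_i(a^{ij}(x,t)\p_ju)=0&\quad\text{in }Q_1^+,\\
u\ge0,\quad -\p_nu\ge0,\quad u\,\p_nu=0&\quad\text{on }Q_1'.
\end{split}
\end{equation}
The matrix $(a^{ij})$ is symmetric and satisfies the hypotheses of Arya and Shi \cite{AS24}:
\begin{itemize}
\item[(i)] $a^{ij}(0,0)=\delta^{ij}$, and the eigenvalues of $(a^{ij})$ lie in $[\frac78,\frac98]$;
\item[(ii)] $a^{ij},\nabla a^{ij},\p_ta^{ij}\in L^p(Q_1^+)$ for some $p>n+2$;
\item[(iii)] $a^{in}=0$ on $Q_1'$ for $i<n$.
\end{itemize}
We place the point under study at the origin, which is assumed to lie on the free boundary $\Gamma_u:=\p_{Q_1'}\{u>0\}$. Let $\tilde u:=\psi u$, where $\psi=\psi(|x|)$ is a smooth cut-off, equal to $1$ in $B_{1/2}$ and supported in $B_{2/3}$. With $G(x,t):=(-4\pi t)^{-n/2}e^{|x|^2/4t}$, the \emph{vanishing order} is
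\[
\kappa:=\limsup_{r\to0+}\frac{\ln H_u(r)}{2\ln r},\qquad H_u(r):=\frac1{r^2}\int_{-r^2}^{-r^2/4}\int_{\R^n_+}\tilde u^2G\,dxdt .
\]
Let $\gamma$ and $\gamma'$ be the measures with density $(2\pi)^{-(n-1)/2}e^{-|y|^2/2}$ on $\R^n_+$ and on $\R^{n-1}=\p\R^n_+$. A \emph{blow-up} is a limit in $L^2(\gamma)$ of
\[
\frac{\tilde u(r\,\cdot,-r^2/2)}{\|\tilde u(r\,\cdot,-r^2/2)\|_{L^2(\gamma)}}
\]
along a sequence $r\to0$. A nonzero $\phi\in H^1(\gamma)$ is a \emph{profile of frequency $\kappa$} if
\[
u_\phi(x,t):=(-2t)^{\kappa/2}\phi\big(x/\sqrt{-2t}\big)
\]
solves the Signorini problem for the heat operator in $\R^n_+\times(-\infty,0)$, cf. Definition \ref{defi:profile}. We write $\F_n$ for the set of all frequencies.

Two questions underlie the study of $\Gamma_u$: which numbers belong to $\F_n$, and whether blow-ups are unique. So far the blow-ups are understood when $\kappa=\frac32$ and when $\kappa$ is an integer. Below we turn both questions, for all remaining orders, into questions about functions of finitely many variables, and we answer them in several cases.

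\subsection{Main results}
For $f\in L^2(\gamma')$ let $f=\sum_{l\ge0}f_l$ be the expansion in Hermite polynomials, with $f_l$ the part of degree $l$. For non-integer $\kappa$ put
\begin{equation}\label{eq:T}
T_\kappa(f):=\sum_{l\ge0}m(\kappa-l)\|f_l\|_{L^2(\gamma')}^2,\qquad m(\nu):=\sqrt2\,\frac{\Gamma(\frac{1-\nu}2)}{\Gamma(-\frac\nu2)} .
\end{equation}
Given $k\in\N=\{0,1,\dots\}$, let $I_k:=(2k+1,2k+2)$. Let $\PP_k$ be the space of odd polynomials on $\R^{n-1}$ of degree at most $2k+1$, and $\Pi_k$ the orthogonal projection of $L^2(\gamma')$ onto it. For $\kappa\in I_k$ and $q\in\PP_k$ define
\begin{equation}\label{eq:F}
F_\kappa(q):=\min\{T_\kappa(f):\ f\ge0,\ \Pi_kf=q\}.
\end{equation}
This turns out to be a strictly convex minimization problem. If $q\ne0$, the equation $F_\kappa(q)=0$ has exactly one solution $\kappa\in I_k$. We denote it by $K_k(q)$ and call $K_k$ the \emph{reduced frequency function}.

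\begin{thm}\label{thm:freq}
Let $n\ge2$ and $k\in\N$. The function $K_k:\PP_k\setminus\{0\}\to I_k$ is of class $C^1$, homogeneous of degree zero and invariant under $O(n-1)$. Moreover:
\begin{itemize}
\item[(i)] The map $\phi\mapsto q=\Pi_k(\phi(\cdot,0))$ is a bijection from the profiles with frequency in $I_k$ onto the critical points of $K_k$, and the frequency of $\phi$ is $K_k(q)$. One has
\[
\F_n=\N\cup\bigcup_{k\in\N}\{K_k(q):\ \nabla K_k(q)=0\}.
\]
\item[(ii)] If $k\ge1$, the frequency $\kappa_k^*:=\max K_k$ satisfies $2k+\frac32<\kappa_k^*<2k+2$. If $k\ge2$, the frequency $\min K_k$ lies in $(2k+1,2k+\frac32)$.
\item[(iii)] The set $\F_2$ is countable.
\end{itemize}
\end{thm}

\begin{rmk}
The stationary problem in the plane has only the frequencies $k$ and $2k+\frac32$, $k\in\N$. By (ii), this list is incomplete for the parabolic problem in the plane. Each non-integer frequency is the vanishing order of $u_\phi$ at a free boundary point. Indeed, $\phi$ is neither a Dirichlet nor a Neumann eigenfunction, so it has a free boundary point $y_0$, and the curve $t\mapsto(\sqrt{-2t}\,y_0,t)$ ends at the origin.
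\end{rmk}

The function $K_k$ also controls the convergence to blow-ups. This is the content of the second theorem.

\begin{thm}\label{thm:unique}
Let $u$ solve \eqref{eq:main} and let $(0,0)\in\Gamma_u$ have vanishing order $\kappa<\infty$. Then $\kappa\in\F_n$, and every blow-up is a profile of frequency $\kappa$. Moreover:
\begin{itemize}
\item[(i)] If $n\ge2$ and $\kappa=\kappa_k^*$ for some $k\in\N$, there are a profile $\phi$ of frequency $\kappa$ and constants $C,\alpha>0$ such that, for small $|t|$,
\begin{equation}\label{eq:rate}
\int_{\R^n_+}|\tilde u(x,t)-u_\phi(x,t)|^2G(x,t)\,dx\le C|t|^{\kappa+\alpha}.
\end{equation}
The same is true whenever one blow-up corresponds to a local maximum of some $K_k$.
\item[(ii)] If $n=2$ and $3<\kappa<4$, the blow-up is unique.
\end{itemize}
\end{thm}

\begin{rmk}
For $k=0$, invariance under $O(n-1)$ makes $K_0$ constant. The two theorems then give back the classification of the profiles of frequency $\frac32$ and the rate of convergence at regular points. For the heat operator in the plane, (ii) and the results at integer orders in \cite{DGPT,CCT26} give uniqueness of the blow-up at every free boundary point of order at most $5$.
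\end{rmk}

We do not prove uniqueness of blow-ups at every point, and we do not know whether $\F_n$ is countable for $n\ge3$. For the first problem, Proposition \ref{prop:criterion} shows that a one-sided \L ojasiewicz inequality for $K_k$ at a single blow-up would suffice.

The proofs start from the signs of the multipliers in \eqref{eq:T}. If $\kappa\in I_k$, then $m(\kappa-l)$ is negative exactly when $l$ is odd and $l\le2k+1$. Hence the failure of convexity is confined to $\PP_k$. Since no nonzero element of $\PP_k$ is nonnegative, the constraint is always active, and $F_\kappa(q)$ changes sign inside $I_k$. The outcome is a reduction to finite dimensions that is global and needs no information on the free boundary of the profiles. Lemma \ref{lem:compare} shows that the frequency of a rescaled solution agrees with $K_k$ up to the square of its homogeneity defect. Near a maximum of $K_k$ this is an inequality of epiperimetric type, which gives \eqref{eq:rate}.

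\subsection{Background and known results}
For the heat operator, Danielli, Garofalo, Petrosyan and To \cite{DGPT} used Poon's frequency \cite{Poon96} to prove optimal regularity, the absence of frequencies in $(1,2)\setminus\{\frac32\}$, and uniqueness of blow-ups at even orders. Shi \cite{Shi20} treated the problem as a constrained gradient flow and obtained rates of convergence at the orders $\frac32$ and $2k$, together with gaps around $2k$. The absence of frequencies in $(2,3)$ is due to Colombo \cite{Col25}. Uniqueness at odd orders was proved by Carducci, Colombo and Torres-Latorre \cite{CCT26}. For $W^{1,1}_p$ coefficients, Arya and Shi established a Carleman estimate and studied the order $\frac32$ in \cite{AS24} and the even orders in \cite{AS26}. Their estimates are our only input on the variable coefficients.

In the stationary problem, blow-ups are known to be unique at the order $\frac32$ \cite{ACS08} and at integer orders \cite{GP09,CSV20,FRS20,SY23}. Savin and Yu \cite{SY22} proved uniqueness for half-space blow-ups of frequency $\frac72$ in $\R^3$. Franceschini and Savin showed that there are no frequencies in $(2k,2k+1)$ \cite{FS24}, and they constructed homogeneous solutions in $\R^3$ with frequencies outside the planar list \cite{FS25}. These examples belong to $\F_n$ for $n\ge3$. To our knowledge, no such frequency was known in $\F_2$, and no uniqueness theorem was available at any order outside $\frac12\mathbb Z$.

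Several of our tools have been used elsewhere. The exclusion of the intervals $(2k,2k+1)$ is the argument of \cite{FS24}, written for the Gaussian measure. Minimizing over the convex directions is the saddle point reduction of \cite{Am79}, which has been applied to the Fu\v c\'ik spectrum in \cite{CC10}. The convergence argument follows \L ojasiewicz and Simon \cite{Lo65,Si83}, and was adapted to variational inequalities in \cite{CSV20b}. Convergence in the presence of one neutral direction is a known principle for smooth gradient systems \cite{HR92}. The Sard theorem for analytic functionals is from \cite{FNSS}. The half-line eigenfunctions of Section \ref{subsec:extreme} are parabolic counterparts of the half-space solutions in \cite{SY22}.

\subsection{Plan of the paper}
Section \ref{sec:pre} introduces the self-similar variables and identifies \eqref{eq:T} as a Dirichlet-to-Neumann form. In Section \ref{sec:reduced} we construct $K_k$ and prove Theorem \ref{thm:freq}(i) and (ii). Theorem \ref{thm:unique} is proved in Section \ref{sec:unique}, and Theorem \ref{thm:freq}(iii) in Section \ref{sec:plane}. The appendix contains two auxiliary lemmas.

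\section{Preliminaries}\label{sec:pre}
\subsection{Notations}
Let $H:=L^2(\R^n_+,\gamma)$, with product $\langle\cdot,\cdot\rangle$ and norm $\|\cdot\|$. The space $X:=H^1(\R^n_+,\gamma)$ is compactly embedded in $H$. We denote by $\tr:X\to L^2(\gamma')$ the trace and by $\langle\cdot,\cdot\rangle'$ the product of $L^2(\gamma')$. Let $Y:=\tr X$, with the quotient norm, and
\[
X_0:=\ker\tr,\qquad Y_+:=\{f\in Y:f\ge0\},\qquad \C:=\{v\in X:\tr v\in Y_+\}.
\]
We use the bilinear forms
\[
\D(v,z):=\int_{\R^n_+}\nabla v\cdot\nabla z\,d\gamma,\qquad W_\kappa(v,z):=\D(v,z)-\kappa\langle v,z\rangle,
\]
and write $\D(v):=\D(v,v)$, and likewise for other forms. With $\mathcal L:=-\Delta+y\cdot\nabla$, Green's formula reads
\begin{equation}\label{eq:green}
W_\kappa(v,z)=\langle\mathcal Lv-\kappa v,z\rangle+\langle-\p_nv,\tr z\rangle'.
\end{equation}

\subsection{Classes of solutions}
\begin{defi}[Profiles]\label{defi:profile}
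A function $\phi\in\C\setminus\{0\}$ is a profile of frequency $\kappa$ if
\begin{equation}\label{eq:profile}
W_\kappa(\phi,z-\phi)\ge0\quad\text{for all }z\in\C .
\end{equation}
\end{defi}
The choices $z=0$ and $z=2\phi$ give $W_\kappa(\phi)=0$, so $\kappa\ge0$. Solutions for the heat operator satisfy
\begin{equation}\label{eq:optreg}
\|u\|_{H^{3/2,3/4}(\overline{Q_{1/4}^+})}\le C\|u\|_{L^2(Q_1^+)},
\end{equation}
cf. \cite{DGPT} and \cite[Theorem 1]{AS24}. Applied to $u_\phi$, this shows that $\phi\in C^1(\overline{\R^n_+})$, so the boundary conditions hold pointwise.

\begin{defi}[Perturbed flows]\label{defi:flow}
Let $\kappa\ge0$ and $b\in L^2_{loc}([s_0,\infty);H)$. We call $v\in H^1_{loc}([s_0,\infty);H)$ a $\kappa$-flow with forcing $b$ if, for almost every $s$, $v(s)\in\C$ and
\begin{equation}\label{eq:flow}
W_\kappa(v,z-v)\ge\langle b-v',z-v\rangle\quad\text{for all }z\in\C .
\end{equation}
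The flow is admissible if, for some $\sigma>0$,
\begin{equation}\label{eq:adm}
\int_s^{s+1}\|b\|^2\le Ce^{-\sigma s},\qquad\lim_{s\to\infty}\frac1s\ln\int_s^{s+1}\|v\|^2=0 .
\end{equation}
\end{defi}

The function $\tilde u$ belongs to $W^{2,1}_2$ by \cite{AU96}. Since $\psi$ is radial, $\tilde u$ satisfies the boundary conditions in \eqref{eq:main}. We quote the following from \cite[Proposition 4.3 and the proof of Proposition 5.2]{AS24}, in the case of zero inhomogeneity.

\begin{prop}[Arya--Shi]\label{prop:AS}
Let $(0,0)\in\Gamma_u$ have vanishing order $\kappa<\infty$. Then the $\limsup$ defining $\kappa$ is a limit. Moreover, there is $\sigma>0$ such that, for small $r$,
\[
\int_{-r^2}^{-r^2/4}\int_{\R^n_+}t^2\,|(\p_t-\Delta)\tilde u|^2G\,dxdt\le Cr^{2\kappa+2+\sigma}.
\]
\end{prop}

Set $(x,t)=(e^{-s}y,-e^{-2s}/2)$ and
\begin{equation}\label{eq:v}
v(y,s):=e^{\kappa s}\tilde u(x,t),\qquad b(y,s):=e^{(\kappa-2)s}(\p_t-\Delta)\tilde u(x,t).
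\end{equation}
Then $G\,dx=(2\pi)^{-1/2}d\gamma$ and $\p_sv+\mathcal Lv-\kappa v=b$. By \eqref{eq:green} and Proposition \ref{prop:AS}, $v$ is an admissible $\kappa$-flow.

\subsection{The boundary form}
The Dirichlet eigenfunctions of $\mathcal L$ in $\R^n_+$ are the Hermite polynomials that are odd in $y_n$, and the eigenvalues are the positive integers. Suppose that $\kappa$ is not one of them. Then $W_\kappa$ defines an isomorphism $X_0\to X_0^*$. Thus each $f\in Y$ has a unique extension $E_\kappa f\in X$ with $W_\kappa(E_\kappa f,z)=0$ for all $z\in X_0$, and $E_\kappa:Y\to X$ depends analytically on $\kappa$. We claim that
\begin{equation}\label{eq:DtN}
T_\kappa(f,g):=W_\kappa(E_\kappa f,E_\kappa g)=\sum_{l\ge0}m(\kappa-l)\langle f_l,g_l\rangle',
\end{equation}
in agreement with \eqref{eq:T}. Let $h_\nu$ be the solution of $-h''+\xi h'=\nu h$ with $h_\nu(\xi)\sim\xi^\nu$ at $+\infty$. By \cite[\S12.2]{DLMF},
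\[
h_\nu(0)=\frac{2^{\nu/2}\sqrt\pi}{\Gamma(\frac{1-\nu}2)},\qquad h_\nu'(0)=-\frac{2^{(\nu+1)/2}\sqrt\pi}{\Gamma(-\frac\nu2)} .
\]
We have $E_\kappa f_l=f_l(y')h_{\kappa-l}(y_n)/h_{\kappa-l}(0)$, and \eqref{eq:green} gives \eqref{eq:DtN} for $f=f_l$. The Hermite expansion in $y'$ is orthogonal in $X$, so polynomials are dense in $Y$, and \eqref{eq:DtN} follows.

Since $\p_\kappa E_\kappa f\in X_0$, we also have
\begin{equation}\label{eq:dT}
\p_\kappa T_\kappa(f)=-\|E_\kappa f\|^2 .
\end{equation}
From the formula for $m$ one reads off that, for $j\in\N$,
\begin{equation}\label{eq:signs}
\begin{gathered}
m>0\text{ on }(-\infty,0)\text{ and on }(2j+1,2j+2),\qquad m<0\text{ on }(2j,2j+1),\\
m(2j)=0,\qquad m(\nu)\to-\infty\text{ as }\nu\uparrow2j+1,
\end{gathered}
\end{equation}
and that $m(\nu)\sim|\nu|^{1/2}$ as $\nu\to-\infty$. Note that $\|f\|_Y^2=T_{-1}(f)$, and that $\PP_k$ is the sum of the Hermite spaces of degrees $1,3,\dots,2k+1$. Therefore, locally uniformly in $\kappa\in I_k$,
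\begin{equation}\label{eq:coercive}
T_\kappa(h)\ge c\|h\|_Y^2\quad\text{for all }h\in Y\text{ with }\Pi_kh=0 .
\end{equation}

Finally, let $\kappa\notin\N$. Testing \eqref{eq:profile} with $z\in\phi+X_0$, we see that $\phi$ is a profile of frequency $\kappa$ if and only if $\phi=E_\kappa f$ with $f\in Y_+\setminus\{0\}$ and
\begin{equation}\label{eq:bdryVI}
T_\kappa(f,g-f)\ge0\quad\text{for all }g\in Y_+ .
\end{equation}

\section{The reduced frequency function}\label{sec:reduced}
In this section $k$ is fixed and we write $\PP,\Pi,K$ for $\PP_k,\Pi_k,K_k$. The space $\PP$ carries the product $\langle\cdot,\cdot\rangle'$, with norm $|\cdot|$.

\subsection{Construction}
\begin{lem}\label{lem:F}
Let $\kappa\in I_k$ and $q\in\PP$.
\begin{itemize}
\item[(i)] The minimum in \eqref{eq:F} is attained at a unique $f=f_{\kappa,q}\in Y_+$, which depends continuously on $(\kappa,q)$.
\item[(ii)] If $q\ne0$, there is exactly one $\zeta\in\PP$ such that
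\begin{equation}\label{eq:mult}
T_\kappa(f,g-f)\ge\langle\zeta,g-f\rangle'\quad\text{for all }g\in Y_+ .
\end{equation}
\item[(iii)] $F$ is $C^1$ on $I_k\times(\PP\setminus\{0\})$, with $\nabla_qF=2\zeta$ and $\p_\kappa F=-\|E_\kappa f\|^2<0$.
\item[(iv)] If $q\ne0$, then $F_\kappa(q)>0$ for $\kappa$ near $2k+1$, and $F_\kappa(q)<0$ for $\kappa$ near $2k+2$.
\end{itemize}
\end{lem}
\begin{proof}
\emph{Proof for (i):} Writing $f=q+h$ we get
\[
F_\kappa(q)=T_\kappa(q)+\Phi_\kappa(q),\qquad\Phi_\kappa(q):=\min\{T_\kappa(h):\ h\in Y,\ \Pi h=0,\ h\ge-q\}.
\]
The even polynomial $h=M(1+|y'|^2)^{k+1}$ is a competitor for large $M$. By \eqref{eq:coercive} there is a unique minimizer. The function $\Phi_\kappa$ is finite and convex on $\PP$, hence continuous. On $\ker\Pi$ the forms $T_\kappa$ are uniformly coercive and continuous in $\kappa$, so $\Phi$ is jointly continuous.

Let $(\kappa_j,q_j)\to(\kappa,q)$. The minimizers $h_j$ are bounded, and any weak limit $h$ satisfies $\Pi h=0$, $h\ge-q$ and $T_\kappa(h)\le\lim T_\kappa(h_j)=\Phi_\kappa(q)$. So $h$ is the minimizer, and the convergence is strong because the norms converge.

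\emph{Proof for (ii):} Let $h=f-q$. A vector $\xi\in\PP$ is a subgradient of $\Phi_\kappa$ at $q$ if and only if $f$ minimizes the convex functional $g\mapsto T_\kappa(g-\Pi g)-\langle\xi,g\rangle'$ on $Y_+$. This means that
\[
2T_\kappa(h,g-f)\ge\langle\xi,g-f\rangle'\quad\text{for all }g\in Y_+,
\]
which is \eqref{eq:mult} with $2\zeta=\xi+\nabla_qT_\kappa(q)$. Subgradients exist, so $\zeta$ exists.

For $\chi\in C_c^\infty(\R^{n-1})$ and small $\epsilon$, the functions $(1\pm\epsilon\chi)f$ belong to $Y_+$. Hence
\begin{equation}\label{eq:zeta}
T_\kappa(f,\chi f)=\langle\zeta,\chi f\rangle' .
\end{equation}
This determines $\zeta f$. As $f\ne0$ and $\zeta$ is a polynomial, it determines $\zeta$.

\emph{Proof for (iii):} By (ii) the convex function $\Phi_\kappa$ has a unique subgradient at $q$. So it is differentiable there, and $\nabla_qF=2\zeta$. The subgradients are locally bounded in $(\kappa,q)$. Passing to the limit in \eqref{eq:mult} and using uniqueness, we find that $\zeta$ is continuous. Next, minimality gives
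\[
(T_{\kappa'}-T_\kappa)(f_{\kappa',q})\le F_{\kappa'}(q)-F_\kappa(q)\le(T_{\kappa'}-T_\kappa)(f_{\kappa,q}).
\]
Together with \eqref{eq:dT} and (i), this yields the formula for $\p_\kappa F$ and its continuity.

\emph{Proof for (iv):} By \eqref{eq:dT}, $\Phi_\kappa(q)$ is nonincreasing in $\kappa$. It is positive, since $q$ takes negative values and so $h\neq0$. By \eqref{eq:signs}, $T_\kappa(q)\to0$ as $\kappa\downarrow2k+1$ and $T_\kappa(q)\to-\infty$ as $\kappa\uparrow2k+2$. The claim follows.
\end{proof}

By (iii), (iv) and the implicit function theorem, $K$ is well defined and $C^1$. Writing $f_q:=f_{K(q),q}$ and $\zeta_q$ for the corresponding multiplier, we have
\begin{equation}\label{eq:gradK}
T_{K(q)}(f_q)=0,\qquad\nabla K(q)=\frac{2\zeta_q}{\|E_{K(q)}f_q\|^2}.
\end{equation}
Since $F_\kappa$ is homogeneous of degree two and invariant under $O(n-1)$, the function $K$ has the stated symmetries. In particular it attains its maximum and its minimum.

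\begin{proof}[Proof for Theorem \ref{thm:freq}(i)]
If $\nabla K(q)=0$, then $\zeta_q=0$ and \eqref{eq:mult} is \eqref{eq:bdryVI}. So $E_{K(q)}f_q$ is a profile of frequency $K(q)$.

Conversely, let $E_\kappa f$ be a profile of frequency $\kappa\in I_k$, and let $q:=\Pi f$. Since $T_\kappa(f)=0$ and $f\ne0$, \eqref{eq:coercive} shows that $q\ne0$. For $g\in Y_+$ with $\Pi g=q$, \eqref{eq:bdryVI} and \eqref{eq:coercive} give
\[
T_\kappa(g)=T_\kappa(f)+2T_\kappa(f,g-f)+T_\kappa(g-f)\ge T_\kappa(f)=0 .
\]
Thus $F_\kappa(q)=0$, $\kappa=K(q)$ and $f=f_q$. By \eqref{eq:bdryVI} and uniqueness of the multiplier, $\zeta_q=0$. This proves that the map is a bijection.

If $\kappa\in(2j,2j+1)$, then \eqref{eq:bdryVI} with $g=f+1$ gives $m(\kappa)\int f\,d\gamma'\ge0$. Since $m(\kappa)<0$ and $f\geq 0$, we get $f=0$, so there is no profile. Finally, $\Ree(y_1+iy_n)^{2j}$ and $-\Imm(y_1+iy_n)^{2j+1}$ are profiles, so $\N\subset\F_n$.
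\end{proof}

\subsection{The extreme values}\label{subsec:extreme}
We compare with eigenfunctions that vanish on a half-space of $\R^{n-1}$ but violate one of the two sign conditions.

\begin{proof}[Proof for Theorem \ref{thm:freq}(ii)]
Let $\kappa:=2k+\frac32$ and $y_1+iy_n=\rho e^{i\vartheta}$ with $\vartheta\in[0,\pi]$. For $0\le j\le k$ set
\[
\alpha_j:=2j+\tfrac32,\qquad e_j(\xi):=\xi^jL^{(\alpha_j)}_{k-j}(\xi/2),\qquad\phi_j:=\rho^{3/2}e_j(\rho^2)\cos(\alpha_j\vartheta),
\]
where $L_i^{(\alpha)}$ are the Laguerre polynomials. Laguerre's equation gives $\mathcal L\phi_j=\kappa\phi_j$. On $\vartheta=0$ we have $\p_n\phi_j=0$. On $\vartheta=\pi$ we have $\phi_j=0$ and $-\p_n\phi_j=\alpha_j\rho^{1/2}e_j(\rho^2)$.

The polynomial $e_j$ vanishes at $0$ to order exactly $j$. Hence $e_0,\dots,e_k$ is a basis of the polynomials of degree at most $k$. Define a linear map $A$ on this space by $Ae_j:=\alpha_je_j$. For such a polynomial $P$ put
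\[
f:=(y_1)_+^{3/2}P(y_1^2),\qquad\mu:=(-y_1)_+^{1/2}(AP)(y_1^2).
\]
By linearity and \eqref{eq:green},
\begin{equation}\label{eq:half}
T_\kappa(f,g)=\langle\mu,g\rangle'\quad\text{for all }g\in Y,\qquad T_\kappa(f)=0 .
\end{equation}

\emph{Step 1: The maximum.} Let $k\ge1$. Since $\alpha_0$ is the smallest eigenvalue of $A$, the polynomials $\alpha_0^NA^{-N}1$ converge to $e_0/e_0(0)$ as $N\to\infty$. This limit changes sign on $(0,\infty)$. Let $N\ge1$ be the first index for which $P:=A^{-N}1$ is negative somewhere on $(0,\infty)$. Then $\mu\ge0$ and $f\notin Y_+$.

Let $q:=\Pi f$ and $g:=f_{\kappa,q}$. Then $g\ne f$ and $\Pi(g-f)=0$, so \eqref{eq:half} and \eqref{eq:coercive} give
\[
F_\kappa(q)=T_\kappa(g)=2\langle\mu,g\rangle'+T_\kappa(g-f)>0 .
\]
In particular $q\ne0$. As $F$ decreases in $\kappa$, we conclude that $K(q)>\kappa$.

\emph{Step 2: The minimum.} Let $k\ge2$ and $P(\xi):=(\xi-\epsilon)^2$, so that $f\in Y_+$. Since $A\xi^j=\alpha_j\xi^j+O(\xi^{j+1})$,
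\[
(AP)(\epsilon/2)=\big(\tfrac32-\tfrac72+\tfrac{11}8\big)\epsilon^2+O(\epsilon^3)<0
\]
for small $\epsilon>0$. Choose $0\le\chi\in C_c^\infty(\R^{n-1})$ with $\langle\mu,\chi\rangle'<0$. By \eqref{eq:half}, $T_\kappa(f+\tau\chi)<0$ for small $\tau>0$. Hence $q:=\Pi(f+\tau\chi)$ satisfies $F_\kappa(q)<0$, that is, $q\neq 0$ and $K(q)<\kappa$.
\end{proof}

\section{Uniqueness of blow-ups}\label{sec:unique}
\subsection{Blow-ups of admissible flows}
Let $v$ be a $\kappa$-flow. On an interval where $v\ne0$ we set
\[
w:=\frac v{\|v\|},\qquad\lambda:=\D(w),\qquad\tilde b:=\frac b{\|v\|},\qquad\eta:=\frac{b-v'}{\|v\|}+(\kappa-\lambda)w .
\]
Here $\lambda$ is Poon's frequency and $\eta$ measures the failure of self-similarity. By \eqref{eq:flow},
\begin{equation}\label{eq:eta}
W_\lambda(w,z-w)\ge\langle\eta,z-w\rangle\quad\text{for all }z\in\C .
\end{equation}
The choices $z=0$ and $z=2w$ give $\langle\eta,w\rangle=0$. Consequently
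\begin{equation}\label{eq:ode}
(\ln\|v\|)'=\kappa-\lambda+\langle\tilde b,w\rangle,\qquad w'=-\eta+\tilde b-\langle\tilde b,w\rangle w .
\end{equation}
Consider the convex functional on $H$ that equals $\frac12\D$ on $\C$ and $+\infty$ elsewhere. It has the subgradient $b-v'+\kappa v$ at $v$ and the subgradient $\eta+\lambda w$ at $w$. We apply the chain rule for convex functionals \cite[Lemme 3.3]{Br73}, first to $v$ and then to $w$. It shows that $\lambda$ is locally absolutely continuous and
\begin{equation}\label{eq:poon}
\lambda'=2\langle\eta+\lambda w,w'\rangle=-2\|\eta\|^2+2\langle\eta,\tilde b\rangle\le-\|\eta\|^2+\|\tilde b\|^2 .
\end{equation}

\begin{lem}\label{lem:blowup}
Let $v$ be an admissible $\kappa$-flow. Then $v(s)\ne0$ for large $s$, $\int_s^\infty\|\tilde b\|^2\le Ce^{-\sigma s/2}$, and $\lambda(s)\to\kappa$. The function
\[
\E(s):=\lambda(s)-\kappa+2\int_s^\infty\|\tilde b\|^2+e^{-\sigma s/2}
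\]
decreases to $0$, and
\begin{equation}\label{eq:E}
-\E'\ge\|\eta\|^2+\|\tilde b\|^2+\tfrac\sigma2e^{-\sigma s/2},\qquad\|w'\|^2\le-2\E' .
\end{equation}
The set $\Omega$ of limit points of $w(s)$ in $H$ as $s\to\infty$ is nonempty, compact and connected. It consists of profiles of frequency $\kappa$. If $w(s_j)\to\phi$ with $s_j\to\infty$, then $v(s_j+s)/\|v(s_j)\|\to\phi$ in $H$, locally uniformly in $s\in\R$.
\end{lem}
\begin{proof}
From \eqref{eq:flow} we get $\frac12(\|v\|^2)'=-W_\kappa(v)+\langle b,v\rangle\le\kappa\|v\|^2+\|b\|\|v\|$. Hence
\[
\|v(s')\|\le C\big(\|v(s)\|+e^{-\sigma s/2}\big)\quad\text{for }s\le s'\le s+2 .
\]
With \eqref{eq:adm} this gives $s^{-1}\ln\|v(s)\|\to0$, and then the bound on $\tilde b$.

The inequalities \eqref{eq:E} follow from \eqref{eq:poon} and \eqref{eq:ode}. As $\lambda\ge0$, the function $\E$ converges, and so does $\lambda$. The limit of $\lambda$ is $\kappa$, by the first identity in \eqref{eq:ode} and $s^{-1}\ln\|v(s)\|\to0$.

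The curve $w$ is continuous in $H$ and bounded in $X$, so $\Omega$ is nonempty, compact and connected. By \eqref{eq:ode} and \eqref{eq:E}, the variations of $w$ and of $\ln\|v\|$ on $[s-M,s+M]$ tend to $0$ for each $M$. This proves the last assertion.

Let $w(s_j)\to\phi$. Moving each $s_j$ by at most $1$, we may assume that \eqref{eq:eta} holds at $s_j$ and that $\eta(s_j)\to0$. Then $w(s_j)\rightharpoonup\phi$ in $X$. By lower semicontinuity of $\D$, \eqref{eq:eta} passes to the limit and gives \eqref{eq:profile}.
\end{proof}

\subsection{Comparison with the reduced frequency}
Let $\phi$ be a profile of frequency $\kappa$ with $\|\phi\|=1$. For $w\in\C$ with $\|w\|=1$, \eqref{eq:profile} gives $\D(\phi,w)\ge\kappa\langle\phi,w\rangle$, and therefore
\begin{equation}\label{eq:Xclose}
\D(w-\phi)\le\D(w)-\kappa+\kappa\|w-\phi\|^2 .
\end{equation}

\begin{lem}\label{lem:compare}
Let $\phi$ be as above, with $\kappa\in I_k$. There are $\delta,C>0$ with the following property. Let $w\in\C$ and $\eta\in H$ satisfy \eqref{eq:eta} with $\lambda=\D(w)$. Assume that $\|w\|=1$, $\|w-\phi\|<\delta$ and $|\lambda-\kappa|<\delta$. Then $q:=\Pi_k\tr w$ is nonzero and
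\[
|\lambda-K_k(q)|\le C\|\eta\|^2,\qquad|\nabla K_k(q)|\le C\|\eta\| .
\]
\end{lem}
\begin{proof}
By \eqref{eq:Xclose}, $w$ is close to $\phi$ in $X$ when $\delta$ is small. So $q$ is close to $\Pi_k\tr\phi\ne0$, the number $\kappa':=K_k(q)$ is close to $\kappa$, and $f_q$ is close to $\tr\phi$ in $Y$. We write $W,T,E$ for $W_{\kappa'},T_{\kappa'},E_{\kappa'}$, and put $\xi:=\eta+(\lambda-\kappa')w$. Then
\begin{equation}\label{eq:xi}
W(w,z-w)\ge\langle\xi,z-w\rangle\quad\text{for all }z\in\C .
\end{equation}

\emph{Step 1: The value.} Decompose $w=Ef+d$ with $f=\tr w$ and $d\in X_0$. By \eqref{eq:xi}, $W(d,z)=\langle\xi,z\rangle$ for all $z\in X_0$, so $\|d\|_X\le C\|\xi\|$. Taking $z=w+E(g-f)$ in \eqref{eq:xi}, we also get
\begin{equation}\label{eq:fVI}
T(f,g-f)\ge\langle\xi,E(g-f)\rangle\quad\text{for all }g\in Y_+ .
\end{equation}
Let $h:=f_q-f$, so that $\Pi_kh=0$. By \eqref{eq:fVI} and \eqref{eq:mult},
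\[
T(f,h)\ge-C\|\xi\|\|h\|_Y,\qquad T(f_q,h)\le0 .
\]
Subtracting and using \eqref{eq:coercive}, we obtain $\|h\|_Y\le C\|\xi\|$. Since $f_q$ is the minimizer and $T(f_q)=0$,
\[
0\le T(f)=-2T(f,h)-T(h)\le C\|\xi\|^2 .
\]
Now $\lambda-\kappa'=W(w)=T(f)+W(d)$. Hence
\[
|\lambda-\kappa'|\le C\|\xi\|^2\le C\|\eta\|^2+C|\lambda-\kappa'|^2 .
\]
For small $\delta$ the last term can be absorbed, which proves the first estimate. As $|\lambda-\kappa'|\le1$, it also follows that $\|\xi\|\le C\|\eta\|$.

\emph{Step 2: The gradient.} For $\chi\in C_c^\infty(\R^{n-1})$, \eqref{eq:fVI} gives $T(f,\chi f)=\langle\xi,E(\chi f)\rangle$. Comparing with \eqref{eq:zeta} and using $\|h\|_Y\le C\|\xi\|$, we get
\[
|\langle\zeta_q,\chi f_q\rangle'|\le C\|\chi\|_{C^1}\|\xi\| .
\]
Fix $0\le\chi_0\in C_c^\infty(\R^{n-1})$ with $\chi_0\tr\phi\ne0$. The quadratic form $\zeta\mapsto\int\chi_0\zeta^2\tr\phi\,d\gamma'$ is positive definite on $\PP_k$. For small $\delta$ it stays uniformly so when $\tr\phi$ is replaced by $f_q$. The choice $\chi=\chi_0\zeta_q$ then yields $|\zeta_q|\le C\|\xi\|$. The second estimate follows from \eqref{eq:gradK}.
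\end{proof}

\subsection{Convergence}
\begin{prop}\label{prop:criterion}
Let $v$ be an admissible $\kappa$-flow with $\kappa\in I_k$, and let $\phi\in\Omega$. Suppose that, for some $\theta\in(\frac12,1]$,
\begin{equation}\label{eq:loj}
K_k(q)-\kappa\le C|\nabla K_k(q)|^{2\theta}\quad\text{for all $q$ near }\Pi_k\tr\phi .
\end{equation}
Then $w(s)\to\phi$. If $\theta=1$, there are $c,\alpha>0$ such that $\|v(s)-c\phi\|\le Ce^{-\alpha s}$.
\end{prop}
\begin{proof}
Take $\delta$ from Lemma \ref{lem:compare}. By \eqref{eq:Xclose} we may decrease it so that \eqref{eq:loj} applies to all $q$ occurring there. For almost every large $s$ with $\|w(s)-\phi\|<\delta$, we then have
\[
\lambda-\kappa\le C\|\eta\|^2+C\|\eta\|^{2\theta}.
\]
By \eqref{eq:E} and the bound on $\tilde b$, this gives $\E\le C|\E'|+C|\E'|^\theta$. Since $\E\le1$ for large $s$, it follows that $\E\le C|\E'|^\theta$. With $\beta:=1-\frac1{2\theta}>0$ we deduce
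\begin{equation}\label{eq:length}
\|w'\|\le C|\E'|^{1/2}\le C|\E'|\,\E^{-\frac1{2\theta}}=-\frac C\beta(\E^\beta)' .
\end{equation}
Choose a large $s_1$ with $\|w(s_1)-\phi\|<\delta/2$ and $C\beta^{-1}\E(s_1)^\beta<\delta/2$. By \eqref{eq:length}, $w$ stays within distance $\delta$ of $\phi$ for all $s\ge s_1$, and it has finite length. As $\phi\in\Omega$, it converges to $\phi$, and $\|w(s)-\phi\|\le C\E(s)^\beta$.

If $\theta=1$, then $\E\le-C\E'$, so $\E$ decays exponentially. The same then holds for $\|w-\phi\|$ and for $|\lambda-\kappa|$, and it also holds for $\int_s^\infty\|\tilde b\|$. By \eqref{eq:ode}, $\ln\|v\|$ converges exponentially fast to a finite limit. This gives the last assertion.
\end{proof}

\begin{proof}[Proof for Theorem \ref{thm:unique}]
Let $v$ be the admissible flow \eqref{eq:v}. The blow-ups of $u$ are the elements of $\Omega$, so the first statement follows from Lemma \ref{lem:blowup}.

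\emph{Proof for (i):} At a local maximum of $K_k$ the left hand side of \eqref{eq:loj} is nonpositive, so \eqref{eq:loj} holds with $\theta=1$. If $\kappa=\kappa_k^*$, every blow-up corresponds to a maximum. Proposition \ref{prop:criterion} gives $\|v(s)-c\phi\|\le Ce^{-\alpha s}$. In the original variables this is \eqref{eq:rate} for the profile $c\phi$.

\emph{Proof for (ii):} For $n=2$ the space $\PP_1$ is spanned by $y_1$ and $y_1^3$, so its unit sphere is a circle. Consider the map
\[
\Omega\ni\phi\mapsto\frac{\Pi_1\tr\phi}{|\Pi_1\tr\phi|}.
\]
It is continuous by \eqref{eq:Xclose} and injective by Theorem \ref{thm:freq}(i). Suppose that the connected set $\Omega$ has more than one point. Then its image contains an open arc, on which $K_1\equiv\kappa$. Every point of this arc is a local maximum of $K_1$. By (i), $\Omega$ is a single point, which is a contradiction.
\end{proof}

\section{Frequencies in the plane}\label{sec:plane}
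In this section $n=2$. We first show that the contact set of a profile is described by finitely many parameters. Since the boundary line is not compact, free boundary points could also accumulate at infinity. This is excluded by a blow-up of $u_\phi$ at the final time.

\begin{lem}\label{lem:finite}
For every profile $\phi$, the set $Z:=\{\xi\in\R:\phi(\xi,0)=\p_2\phi(\xi,0)=0\}$ is finite.
\end{lem}
\begin{proof}
Let $\kappa$ be the frequency of $\phi$ and let $u:=u_\phi$. Then
\begin{equation}\label{eq:euler}
x\cdot\nabla u+2t\p_tu=\kappa u .
\end{equation}
By Lemma \ref{lem:growth}, the functions $u$, $\nabla u$ and $\p_tu=\Delta u$ grow at most polynomially in $x$, locally uniformly in $t<0$.

\emph{Step 1: Blow-ups of $u$.} Fix $x_0\in\R\times\{0\}$ and $t_0\le0$. The function
\[
V(y,s):=u(x_0+e^{-s}y,\,t_0-e^{-2s}/2)
\]
is a $0$-flow without forcing, and $V(s)\ne0$ for all $s$. By \eqref{eq:poon} its frequency decreases to some $\kappa_0\ge0$. By \eqref{eq:ode}, $e^{\kappa_0s}V$ is an admissible $\kappa_0$-flow.

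Given $r_j\to0$, Lemma \ref{lem:blowup} provides a subsequence, constants $c_j>0$ and a profile $\phi_0$ of frequency $\kappa_0$ such that
\[
u_j(x,t):=c_ju(x_0+r_jx,\,t_0+r_j^2t)\to u_{\phi_0}(x,t)
\]
in $L^2_{loc}(\overline{\R^2_+}\times(-\infty,0))$. By \eqref{eq:optreg}, $u_j$ and $\nabla u_j$ converge locally uniformly up to the boundary. The identity \eqref{eq:euler} becomes
\begin{equation}\label{eq:eulerj}
r_j^{-1}(x_0+r_jx)\cdot\nabla u_j+2r_j^{-2}(t_0+r_j^2t)\,\p_tu_j=\kappa u_j .
\end{equation}

\emph{Step 2: $Z$ has no accumulation point.} Suppose that $\xi_j\in Z\setminus\{\xi\}$ and $\xi_j\to\xi$. Take $x_0=(\xi,0)$, $t_0=-\frac12$ and $r_j=|\xi_j-\xi|$. Multiplying \eqref{eq:eulerj} by $r_j^2$ and passing to the limit, we find $\p_tu_{\phi_0}=0$. So in polar coordinates $u_{\phi_0}=\rho^{\kappa_0}g(\vartheta)$, with $g''+\kappa_0^2g=0$.

On the other hand, $u$ and $\p_2u$ vanish at $x=(\xi_j\sqrt{1+2r_j^2},0)$, $t=-\frac12-r_j^2$. After rescaling, these points converge along a subsequence to $x=(\pm1,0)$, $t=-1$. Thus $g=g'=0$ at $\vartheta=0$ or at $\vartheta=\pi$. Then $g\equiv0$, which is impossible.

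\emph{Step 3: $Z$ is bounded.} Suppose that $\xi_j\in Z$ and $\xi_j\to\pm\infty$. Take $x_0=(\pm1,0)$, $t_0=0$ and $r_j=1/|\xi_j|$. Multiplying \eqref{eq:eulerj} by $r_j$, we find $\p_1u_{\phi_0}=0$. So $\phi_0=\phi_0(y_2)$ solves $-\phi_0''+y_2\phi_0'=\kappa_0\phi_0$. Since $u_j$ and $\p_2u_j$ vanish at $x=0$, $t=-\frac12$, we get $\phi_0(0)=\phi_0'(0)=0$. Then $\phi_0\equiv0$, which is again impossible.
\end{proof}

\begin{proof}[Proof for Theorem \ref{thm:freq}(iii)]
By a \emph{configuration} we mean a finite union of disjoint closed intervals of $\R$, bounded or not, each of positive length. Given a configuration $\Lambda$, let $X_\Lambda$ be the space of $z\in X$ with $\tr z=0$ on $\Lambda$.

\emph{Step 1: Analytic functionals.} Let $\Lambda$ have endpoints $a_1<\dots<a_N$. Choose $\chi_i\in C_c^\infty(\R^2)$ with $\chi_i(a_j,0)=\delta_{ij}$. For $\tau$ in a small ball $B\subset\R^N$ centered at the origin,
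\[
\Psi_\tau(y):=\Big(y_1+\sum_i\tau_i\chi_i(y),\ y_2\Big)
\]
is a diffeomorphism of $\overline{\R^2_+}$. It maps $\Lambda$ to a configuration with endpoints $a_i+\tau_i$. Countably many such families contain all configurations. On $B\times(X_\Lambda\setminus\{0\})$ define
\[
R(\tau,z):=\frac{\D(z\circ\Psi_\tau^{-1})}{\|z\circ\Psi_\tau^{-1}\|^2}.
\]
After a change of variables, the numerator and the denominator are quadratic forms in $z$. Their coefficients, relative to $\gamma$, depend analytically on $\tau$ with values in $L^\infty$. So $R$ is real analytic.

At a critical point with value $\lambda$, the Hessian in $z$ is a positive multiple of the form $z\mapsto W_\lambda(z\circ\Psi_\tau^{-1})$. This is a compact perturbation of a coercive form. Since $\tau$ is finite dimensional, the full Hessian is a Fredholm operator. By Lemma \ref{lem:sard}, $R$ has at most countably many critical values.

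\emph{Step 2: Profiles are critical points.} Let $\phi$ be a profile of frequency $\kappa$. On each component of $\R\setminus Z$, either $\phi>0$ throughout or $\p_2\phi<0$ throughout. By Lemma \ref{lem:finite}, the closure of $\{\xi:\p_2\phi(\xi,0)<0\}$ is therefore a configuration. Write it as $\Psi_\tau(\Lambda)$ for one of the countably many families, and let $z:=\phi\circ\Psi_\tau\in X_\Lambda$. By \eqref{eq:green}, $W_\kappa(\phi,\cdot)$ vanishes on $X_{\Psi_\tau(\Lambda)}$. Hence $R(\tau,z)=\kappa$ and $\p_zR(\tau,z)=0$.

For $\tau'$ near $\tau$, the function $\phi_{\tau'}:=z\circ\Psi_{\tau'}^{-1}$ lies in $\C$, and $\|\phi_{\tau'}-\phi\|\le C|\tau'-\tau|$. So \eqref{eq:profile} gives
\[
W_\kappa(\phi_{\tau'})=2W_\kappa(\phi,\phi_{\tau'}-\phi)+W_\kappa(\phi_{\tau'}-\phi)\ge-\kappa\|\phi_{\tau'}-\phi\|^2 .
\]
Thus $R(\tau',z)\ge\kappa-C|\tau'-\tau|^2$, which forces $\p_\tau R(\tau,z)=0$. So $\kappa$ is a critical value of one of the countably many functionals of Step 1.
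\end{proof}

\appendix
\section{Appendix}
\subsection{Growth of profiles}
\begin{lem}\label{lem:growth}
A profile $\phi$ of frequency $\kappa$ satisfies $|\phi(y)|+|\nabla\phi(y)|\le C(2+|y|)^\kappa$.
\end{lem}
\begin{proof}
Let $\chi\ge0$ be Lipschitz with compact support in $\overline{\R^n_+}$, and let $\phi_\epsilon:=(\phi^2+\epsilon^2)^{1/2}$. The functions $(1\pm\tau\chi/\phi_\epsilon)\phi$ belong to $\C$ for small $\tau$, so $W_\kappa(\phi,\chi\phi/\phi_\epsilon)=0$. Dropping the nonnegative term $\int\chi\epsilon^2\phi_\epsilon^{-3}|\nabla\phi|^2d\gamma$ and letting $\epsilon\to0$, we get
\[
\D(|\phi|,\chi)\le\kappa\langle|\phi|,\chi\rangle .
\]
By density this holds for all $0\le\chi\in X$.

Let $P_s$ be the semigroup generated by $-\mathcal L$ with Neumann boundary condition. It preserves positivity, so $e^{\kappa s}\langle|\phi|,P_s\chi\rangle$ is nondecreasing in $s$. Therefore $|\phi|\le e^{\kappa s}P_s|\phi|$. By Mehler's formula for the even extension and the Cauchy--Schwarz inequality,
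\[
P_s|\phi|(y)\le C\|\phi\|\exp\big(\tfrac12e^{-2s}|y|^2\big)\quad\text{for }s\ge\ln2 .
\]
The choice $e^s=2+|y|$ gives the bound on $\phi$. The bound on $\nabla\phi$ follows from \eqref{eq:optreg} and interior estimates, applied to $u_\phi$ on cylinders of fixed size near $t=-\frac12$.
\end{proof}

\subsection{Critical values of analytic functionals}
The next lemma is classical, cf. \cite{FNSS}.

\begin{lem}\label{lem:sard}
Let $R$ be real analytic on an open subset of a separable Hilbert space. Assume that its Hessian is Fredholm at every critical point. Then $R$ has at most countably many critical values.
\end{lem}
\begin{proof}
Let $z_0$ be a critical point, and let $N$ be the kernel of the Hessian at $z_0$. It is finite dimensional, and the Hessian is invertible on $N^\perp$. By the analytic implicit function theorem, the points near $z_0$ with $\nabla R\in N$ form an analytic graph $z_0+a+\varphi(a)$ over a neighborhood of $0$ in $N$. Critical points of $R$ near $z_0$ are thus critical points of the analytic function $\varrho(a):=R(z_0+a+\varphi(a))$.

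By \L ojasiewicz's inequality \cite{Lo65}, $|\varrho(a)-\varrho(0)|^{\beta}\le C|\nabla\varrho(a)|$ near $0$ for some $\beta\in(0,1)$. So all these critical points have the value $R(z_0)$. Countably many such neighborhoods cover the critical set.
\end{proof}

\end{document}
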